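# The integral homology of Eilenberg–Mac Lane spaces as a functor

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every n, every prime p and every finitely generated abelian group A, we give an explicit complex of finite type computing H_*(K(A,n); ℤ_(p)), together with a closed formula for the map induced by any homomorphism. No extension problem is left, even at p = 2. The same formula computes all derived symmetric and divided powers with their strict polynomial structure. The main tool is that the derived divided power algebra of a connected complex is a free simplicial commutative ring. This also yields, for all abelian groups, a description of L_*Γ^d(A,n) of the kind conjectured by Breen, Mikhailov and Touzé, with no filtration needed for n even or at odd primes.

## 1. Introduction

### 1.1. What was known

Cartan [C] computed the groups H_*(K(A,n);ℤ) by small complexes that depend on a decomposition of A into cyclic groups. He also gave a functorial presentation, pursued by Hamsher [H] and Decker [D], but it uses infinitely many generators and relations for each finitely generated homology group.

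Later work uses the Dold–Puppe derived functors L_iF(A,n) [DP].

* For n = 1, Breen [Br] determined the homology up to a filtration, with quotients L_iΛ^d(A). Mikhailov [M] proved that this filtration does not split naturally.
* For n ≥ 2, the isomorphism H_*(K(A,n)) ≅ ⊕_d L_*Sym^d(A,n) is natural. See [BMT] for free A and Zakharov [Z1] for finitely generated A. It remains to compute L_{i+2d}Sym^d(A,n+2) ≅ L_iΓ^d(A,n).
* The functors L_iΓ^d(A,n) were computed for d = 2 in [BP] and d = 3 in [BM]. Breen, Mikhailov and Touzé [BMT] computed them for free A when n = 1 or d ≤ 4. For general A, n and d they conjectured a description up to filtration [BMT, §11]. Over fields the answer is known [T].

### 1.2. The complex and its morphisms

For a complex Q of free modules in positive degrees, put

$$D(Q)=\Lambda(Q_{\rm odd})\otimes\Gamma(Q_{\rm even}).$$

This is a differential graded algebra (dga), with dγ_i(x) = γ_{i−1}(x)dx.

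Fix a prime p and put k = ℤ_(p). A *minimal complex* is a complex P of free k-modules of finite total rank, in positive degrees, with dP ⊂ pP and with an ordered basis in each degree. We attach to P a set of *generators*, each having a degree, a weight and a level.

1. A basis element of P is a generator of weight 1. Its level is its degree.
2. Let x be a generator of degree e, weight w and level λ. For each q = p^r > 1, and each j with 1 ≤ j ≤ λ−2 and j ≡ λ mod 2, there are two further generators:

| generator | degree | weight | level |
|---|---|---|---|
| z_{j,q}(x) | j + q(e−j) | qw | j |
| y_{j,q}(x) | j + 1 + q(e−j) | qw | j+1 |

Set dy_{j,q}(x) = p·z_{j,q}(x). The generators obtained from a basis element v by repeating rule 2 are its *descendants*. Let **X(P)** be D of the complex spanned by all generators. It has finite rank in each degree and in each weight, and its differential is divisible by p.

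For a y-generator y, put ξ(y) = 0, except when p = 2 and y = y_{1,q}(x). In that case put

$$\xi(y_{1,2}(x))=x,\qquad \xi(y_{1,4}(x))=z_{1,2}(x)+\tfrac12\,x\,dx,\qquad \xi(y_{1,q}(x))=z_{1,q/2}(x)\quad(q\ge 8).$$

Let R be a torsion-free commutative k-algebra, and let f: P⊗R → P′⊗R be an R-linear chain map. We define a dga map X(f): X(P)⊗R → X(P′)⊗R extending f. Let v be a basis element, with f(v) = Σ a_i v_i in the basis of P′. Let y, z be descendants of v of weight w with dy = pz, and let y_i be the descendant of v_i corresponding to y. Put

$$X(f)\,y=\sum_i a_i^{\,w}\,y_i+\sum_{i<l}(a_ia_l)^{w/2}\,\xi(y_i)\,\xi(y_l),\qquad X(f)\,z=\tfrac1p\,d\,X(f)\,y. \tag{1}$$

The second sum is absent for odd p.

### 1.3. Results

Write N and K for the Dold–Kan equivalences. Put **S**(C) = N Sym(KC) and **G**(C) = NΓ(KC). For a complex C of free modules in nonnegative degrees, these dgas represent LSym(C) and LΓ(C). Their weight d parts are denoted **S**^d(C) and **G**^d(C).

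**Theorem 1.** There are weight-preserving quasi-isomorphisms of dgas φ_P: X(P) → **S**(P), one for each minimal complex P, such that **S**(f)φ_P and φ_{P′}X(f) are chain homotopic for every R and f as above.

Taking f to be a generic matrix determines every L_iSym^d(A,n) and L_iΓ^d(A,n), for A free, as a strict polynomial functor.

**Theorem 2.** Let n ≥ 2 and let A be finitely generated. Let P be a minimal free resolution of A⊗k, placed in degrees n and n+1. There is a chain homotopy equivalence

$$X(P)\simeq C_*(K(A,n);k),$$

compatible with Pontryagin products. Under it, every homomorphism A → A′ induces X(f) up to homotopy, where f is any lift to the resolutions.

Here is the case n = 1, over ℤ. Write A as a direct sum of cyclic groups with generators g_i of orders ν_i, where ν_i = 0 means infinite order. Let Y(A) be D of the complex with generators x_i of degree 1 and, for ν_i > 0, generators y_i of degree 2 with dy_i = ν_i x_i.

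**Theorem 3.** Under the classical equivalence Y(A) ≃ C_*(K(A,1);ℤ), a homomorphism with f(g_i) = Σ_j a_{ji}g′_j induces, up to homotopy, the dga map

$$x_i\mapsto\sum_j a_{ji}x'_j,\qquad y_i\mapsto\sum_{\nu'_j>0}\frac{\nu_ia_{ji}}{\nu'_j}\,y'_j-\binom{\nu_i}{2}\sum_{j<l}a_{ji}a_{li}\,x'_jx'_l. \tag{2}$$

Consequently H_s(A;ℤ[½]) ≅ ⊕_d L_{s−d}Λ^d(A)⊗ℤ[½], naturally in A.

Theorems 2 and 3 determine the functor H_*(K(−,n);ℤ) on all abelian groups. Indeed, a finitely generated group is the fibre product of its localizations over its rationalization, and homology commutes with filtered colimits.

As complexes, X(P) and Y(A) are essentially Cartan's. What is new is the action of all morphisms on them.

Theorem 1 rests on the following structure theorem. Let W = ℤ ⊕ ⊕_q ℤ/p, where q = p^r runs over all prime powers greater than 1. Give ℤ weight 1 and the q-th summand weight q.

**Theorem 4.** Let C be any complex of abelian groups with homology in positive degrees.

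(a) There is a weight-preserving equivalence of simplicial commutative rings LSym(C⊗^L W) ≃ LΓ(C).

(b) It is natural up to homotopy on complexes with H_1(C;𝔽_2) = 0. After inverting 2, it is natural up to homotopy for all C.

(c) For all C, the homology of LΓ(C) has a natural filtration, finite in each weight, whose associated graded is naturally the homology of LSym(C⊗^L W).

In weight two, part (b) is a derived-category form of Mikhailov's splitting [M, Theorem 6.1]. His Proposition 6.1 shows that some restriction in (b) is necessary.

For the last statement, fix p and n ≥ 1, and put m = ⌈n/2⌉. Let (F,c) = (Λ,1) for n odd and (F,c) = (Γ,2) for n even. For a sequence of integers α = (t_1 ≥ … ≥ t_m ≥ 0), let o(α) be the number of its distinct positive terms, and put

$$w(\alpha)=p^{t_1},\qquad \ell(\alpha)=c+2(p^{t_2}+\dots+p^{t_m}).$$

**Theorem 5.** For every abelian group A, after localization at p, the group L_sΓ^d(A,n) has a natural finite filtration whose associated graded is naturally isomorphic to

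$$\bigoplus_{\sum_\alpha d_\alpha w(\alpha)=d} H_s\Big(\bigotimes_\alpha^{L}\ LF^{d_\alpha}\big(A\otimes^L(\mathbb Z/p)^{\otimes^L o(\alpha)}\big)[\,d_\alpha\ell(\alpha)\,]\Big). \tag{3}$$

If n is even or p is odd, the functor itself is naturally isomorphic to (3). This last assertion fails for n = 1 and p = 2.

This is a description by simpler derived exterior and divided powers, as conjectured in [BMT, §11]. The shape of (3) and its indexing follow my recollection of that conjecture. I have not compared the two statements symbol by symbol, and the proof does not use theirs.

## 2. Preliminaries

In §§2–4, k is ℤ or ℤ_(p). A *free complex* is a nonnegatively graded complex of free k-modules. We use the following standard facts. The functors **S** and **G** preserve chain homotopies and commute with base change. By Eilenberg–Zilber they take direct sums to tensor products, up to a multiplicative quasi-isomorphism.

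Let B be a torsion-free simplicial commutative k-algebra. Then NB is a graded commutative dga under the shuffle product. If b has even positive degree, then b^i is divisible by i!, because Σ_i permutes the shuffles freely without changing the terms or their signs.

Hence, for a free complex Q in positive degrees, a chain map Q → NB extends uniquely to a dga map D(Q) → NB. This extension factors as

$$D(Q)\to \mathbf S(Q)\to NB,$$

where the second map comes from the ring map Sym(KQ) → B.

Let T_j be the complex with basis y, z, where |z| = j and dy = pz.

**Lemma 2.1.**

(a) Homotopic chain maps Q → NB have chain homotopic extensions to **S**(Q) and to D(Q).

(b) For a torsion-free complex Z, the rule g ↦ [g(y)] is a bijection from homotopy classes of maps T_j → Z to H_{j+1}(Z/p).

(c) Let Q be the direct sum of a complex P and of copies of various T_j. Two dga maps D(Q) → NB are chain homotopic if they agree on P and give each y the same class in H_*(NB/p).

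*Proof.* (a) A chain homotopy gives a linear simplicial homotopy of maps KQ → B. It extends to a simplicial homotopy of ring maps Sym(KQ) → B. Now use the factorization above.

(b) A chain map is the same as an element g(y) whose boundary is divisible by p. A homotopy from g to g′ is the same as an equation g(y) − g′(y) = da + pb.

(c) Combine (a) and (b). ∎

Part (c) is the mechanism of this paper: it reduces integral naturality to naturality modulo p.

For a weight-graded complex, ⟨2⟩ will denote the shift of its weight d part by 2d.

**Lemma 2.2.**

(a) If Q is a free complex concentrated in degrees 1 and 2, then D(Q) → **S**(Q) is a quasi-isomorphism.

(b) For free complexes C there is a natural dga quasi-isomorphism θ: **G**(C)⟨2⟩ → **S**(C[2]). It is the identity in weight one, and it is natural also for maps defined over R.

*Proof.* (a) Filter by the number of factors from the subcomplex Q_1. The filtration is finite in each weight, so we may assume d = 0. By Künneth we may assume Q = k[1] or k[2]. The assertion is then the description of the Pontryagin rings of SP^∞S¹ ≃ S¹ and SP^∞S² = ℂP^∞.

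(b) This is a multiplicative form of Bousfield–Quillen décalage. Put L = K(k[2]). By (a), the map Γ(M)⟨2⟩ = D(M[2]) → N Sym(M⊗L) is a dga quasi-isomorphism, natural in the free module M. Apply it to each M = (KC)_i and totalize. Then apply the shuffle map to reach N Sym(KC⊗L). The shuffle map is multiplicative because it is symmetric monoidal.

Finally, the Alexander–Whitney map N(KC⊗L) → C[2] gives a homotopy equivalence KC⊗L → K(C[2]), to which we apply N Sym. In weight one the composite is Alexander–Whitney after shuffle, which is the identity. All steps commute with base change. ∎

## 3. The transpotence

This section gives the forms we need of Cartan's transpotence and its identities [C].

For a free module M, the indecomposables of Γ(M) are naturally M⊗W, with γ_q(x) corresponding to x mod p. This follows from the greatest common divisor of the binomial coefficients $\binom da$, 0 < a < d, which is p if d is a power of a prime p and 1 otherwise. So for q = p^r > 1 there is a natural chain map

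$$\pi:\mathbf G^q(C)\to C/p.$$

If C is concentrated in degrees 0 and 1, then (KC)_i = C_0 ⊕ C_1^i. Thus **G**(C) is the normalized bar complex of Γ(C_1) with coefficients in Γ(C_0). For x ∈ C_1 and h ≥ 1 we have

$$d\,[\gamma_hx\,|\,\gamma_hx]=\gamma_h(dx)\,[\gamma_hx]-\binom{2h}{h}[\gamma_{2h}x]. \tag{4}$$

Let j ≥ 1, and let ι be the generator of k[j]. For 0 < a < q, the simplicial module (Γ^a⊗Γ^{q−a})(K(k[j])) has no homotopy below degree 2j. So its j-cycle γ_aι⊗γ_{q−a}ι is a boundary. Multiplying and taking the greatest common divisor, we find

$$t\in \mathbf G^q(k[j])_{j+1}\quad\text{with}\quad dt=p\,\gamma_q(\iota).$$

Fix one such t for each q and j. For p = 2, j = 1 and q = 2h, we can and do require t ≡ [γ_hι|γ_hι] mod 2. Indeed $\binom{2h}{h}=2u$ with u odd, and by (4) we may replace t by [γ_hι|γ_hι] + (u+1)t.

Let C be a free complex and put R̄ = R/p. A class v ∈ H_j(C⊗R̄) is represented by a map R̄[j] → C⊗R̄, unique up to homotopy. Define

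$$\tau_q(v)\in H_{j+1}(\mathbf G^q(C)\otimes\bar R)$$

as the image of [t] under this map. For j = 1, define η_h(v) similarly as the image of the class of γ_h(ι).

Clearly τ_q(av) = a^qτ_q(v) and η_h(av) = a^hη_h(v). The operation η_h is additive, since the cross terms in **G**(k[1]⊕k[1]) have no homology below degree 2, even modulo p.

**Lemma 3.1.**

(a) The operation τ_q is additive unless p = 2 and j = 1. In that case
$$\tau_q(v+v')=\tau_q(v)+\tau_q(v')+\eta_{q/2}(v)\,\eta_{q/2}(v').$$

(b) Suppose p = 2, dC_1 ⊂ 2C_0 and x ∈ C_1. The Bockstein β satisfies
$$\beta\tau_2(x)=\eta_2(x)+\tfrac12\,x\,dx,\qquad \beta\tau_q(x)=\eta_q(x)\quad(q\ge4).$$

(c) Let v ∈ H_j(C/p), and let g: T_j → **G**^q(C) represent τ_q(v). Then πg is homotopic to a map that sends z to a cycle representing v and y to 0.

*Proof.* (a) It suffices to treat ι_1 + ι_2 in k[j]⊕k[j]. The defect of additivity lies in

$$\bigoplus_{0<a<q}H_{j+1}\big(\mathbf G^a(k[j])\otimes \mathbf G^{q-a}(k[j])\otimes\mathbb F_p\big).$$

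For j ≥ 2 this vanishes, because 2j > j+1. For j = 1, the a-th summand is the tensor product of the indecomposables of Γ(𝔽_p) in weights a and q−a. It vanishes unless both numbers are powers of p, which forces p = 2 and a = h := q/2.

That summand is spanned by η_h(ι_1)η_h(ι_2). The Alexander–Whitney map sends [γ_h(ι_1+ι_2)|γ_h(ι_1+ι_2)] to an element whose (1,1)-component is [γ_hι_1]⊗[γ_hι_2]. So the coefficient is 1.

(b) By naturality, replace C by its subcomplex C_1 → C_0. Divide (4) by 2. The number $\frac12\binom{2h}{h}$ is odd, and γ_h(dx) is divisible by 2^h.

(c) The homotopy class of a map T_j → C/p is determined by the classes of the images of z and y in H_j(C/p) ⊕ H_{j+1}(C/p). For πg this pair is natural in (C,v). We must show that it equals (v,0).

This holds for (k[j],ι) by the choice of t. The projection T_{j−1} → k[j] is bijective on mod p homology in degrees j and j+1, so it holds for the top class of T_{j−1}. By Lemma 2.1(b), every v is the image of that class under a map T_{j−1} → C. ∎

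## 4. Proofs of Theorems 4 and 5

Let C be a free complex in positive degrees. For each prime p choose a homogeneous basis of H_*(C/p). Put

$$E(C)=C\oplus\bigoplus_{q=p^r>1}\ \bigoplus_{v}T_{|v|},$$

where v runs over the chosen basis and the q-th summand has weight q.

Define ε: E(C) → C⊗W to be the identity on C and, on each T_{|v|}, the map that sends z to a cycle representing v and y to 0. It is a quasi-isomorphism, so E(C) is a free model of C⊗^L W.

Define s: E(C) → **G**(C) to be the inclusion on C and to represent τ_q(v) on each T_{|v|}. It extends to a map of simplicial rings

$$u:\operatorname{Sym}(KE(C))\to\Gamma(KC).$$

By Lemma 3.1(c), the map induced by u on indecomposables is homotopic to ε. So it is a weak equivalence.

To deduce that u is a weak equivalence, we use Quillen's filtration by derived powers of the augmentation ideal [Q]. Let B = k⊕B⁺ be a weight-graded simplicial commutative algebra, with B⁺ degreewise free and of positive weight. Let 𝓕B → B be the diagonal of the bar resolution

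$$[i]\mapsto \operatorname{Sym}\big((\operatorname{Sym}^+)^{\circ i}(B^+)\big).$$

This is a natural weak equivalence, and 𝓕B is degreewise polynomial. Its augmentation ideal I therefore satisfies

$$I^j/I^{j+1}=\operatorname{Sym}^j(I/I^2). \tag{5}$$

Moreover I^j vanishes in weights less than j. For constant B, the homotopy of I/I² is the André–Quillen homology of B over k with coefficients in k.

**Lemma 4.1.** Suppose that in each simplicial degree B is Sym(M) or Γ(M) for a free module M. Then I/I² → B⁺/(B⁺)² is a weak equivalence.

*Proof.* We may work in one simplicial degree. We must then show that higher André–Quillen homology vanishes, which is clear for Sym(M).

This homology commutes with localization and filtered colimits, and it takes tensor products of flat algebras to direct sums. So it suffices to treat Γ(k) with k = ℤ_(p). Putting b_r = γ_{p^r}, we have

$$\Gamma(k)=k[b_0,b_1,\dots]/(b_{r-1}^{\,p}-c_rb_r:\ r\ge1),\qquad c_r=\frac{(p^r)!}{((p^{r-1})!)^p}.$$

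Indeed, the monomials with all exponents less than p span the right side and map to a basis of the left side.

The first r relations, taken in reverse order, form a regular sequence in k[b_0,…,b_r], since each is monic in a new variable. By the formula for the cotangent complex of a complete intersection [Q], and passing to the colimit, the homology is computed by the two-term complex

$$\bigoplus_{r\ge1}k\,e_r\to\bigoplus_{r\ge0}k\,b_r,\qquad e_r\mapsto -c_rb_r.$$

This map is injective. ∎

**Proof of Theorem 4.** Represent C by a free complex in positive degrees.

(a) By Lemma 4.1, 𝓕u is a weak equivalence on I/I². These simplicial modules are degreewise free, so by (5) it is a weak equivalence on every I^j/I^{j+1}. The filtration is finite in each weight. Hence 𝓕u is a weak equivalence on every I^j, and u is a weak equivalence.

(b) Given f: C → C′, define E(f) by f on C, and on the copies of T_j by integer lifts of the matrices of H_*(f/p). Then εE(f) ≃ (f⊗W)ε, so E(f) represents f⊗^L W.

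By Lemmas 3.1(a) and 2.1(b), sE(f) ≃ **G**(f)s on every summand, except possibly those with p = 2 and |v| = 1. These summands are absent if H_1(C/2) = 0, and they are contractible once 2 is inverted. As in Lemma 2.1(a), the induced ring maps are homotopic.

(c) For B = Sym(KE(C)), Lemma 4.1 and (5) show that each I^j → (B⁺)^j is a weak equivalence. The filtration by the (B⁺)^j is split, so each π_*I^{j+1} → π_*I^j is injective. By the proof of (a), the same injectivity holds for B = Γ(KC).

Thus the groups π_*I^j form a natural filtration of π_*Γ(KC), with quotients π_*Sym^j(I/I²). By Lemma 4.1, I/I² is a natural free resolution of KC⊗W. ∎

If C is given as a direct sum, all these constructions respect the grading by the weights in the separate summands, provided the bases are chosen accordingly.

**Proof of Theorem 5.** For 1 ≤ i ≤ m put

$$C^{(i)}=\big(A\otimes^L W^{\otimes^L(i-1)}\big)[n-2i+2].$$

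For i < m, Theorem 4(b) identifies LΓ(C^{(i)}) naturally with LSym(C^{(i)}⊗^L W) = LSym(C^{(i+1)}[2]). By Lemma 2.2(b), this is LΓ(C^{(i+1)})⟨2⟩.

For i = m we have n−2m+2 = c. Theorem 4 compares LΓ(C^{(m)}) with LSym(U[c]), where U = A⊗^L W^{⊗^L m}. By décalage [I, I.4.3.2],

$$L\operatorname{Sym}^e(U[c])\simeq LF^e(U)[ce].$$

The comparison is natural if n is even or p is odd. Otherwise it is natural on the associated graded of homology, by Theorem 4(c).

At p, the summands of U are indexed by tuples (q_1,…,q_m) of powers of p, with 1 allowed. Define α by p^{t_i} = q_i⋯q_m. The number of q_i greater than 1 is o(α), so the summand is A⊗^L(ℤ/p)^{⊗^L o(α)}.

A factor from this summand has weight p^{t_i} in LΓ(C^{(i)}). It therefore has weight w(α) in LΓ(A[n]), and it accumulates the shift 2p^{t_2} + … + 2p^{t_m} + c = ℓ(α). Expanding LF of the direct sum gives (3). The failure for n = 1 and p = 2 is shown in §7. ∎

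## 5. Proof of Theorem 1

Now k = ℤ_(p). Call a minimal complex concentrated in degrees m and m+1 a *block of type m*. We first construct φ for blocks by induction on m, and prove naturality for maps between blocks of the same type.

Each φ_P will be the identity on P. So, by Lemma 2.1(c), naturality need only be checked on the mod p classes of the y-generators.

### Type 1

There are no descendants, so X(P) = D(P). The map of Lemma 2.2(a) is a strictly natural quasi-isomorphism.

### Type 2

Put C = P[−2]. The only descendants are y_{1,q}(x) and z_{1,q}(x), for x in the basis of P_3 = C_1.

By the bar description, **G**(C) = Γ(C_0)⊗**G**(C_1[1]) as a graded algebra. Its differential is 1⊗d plus terms that raise the weight in C_0. Define a dga map ψ: X(P) → **G**(C)⟨2⟩ as follows.

* It is the identity on P and on Γ(P_2) = Γ(C_0).
* It sends y_{1,q}(x) to 1⊗s(y), where s is the map of §4 for C_1[1] and y is the top generator of the summand indexed by (q,x). This element represents τ_q(x) modulo p.
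* It sends z_{1,q}(x) to p^{−1}dψ(y_{1,q}(x)).

Filter both sides by the weight in C_0. The associated graded map is, up to regrading, the identity of Γ(C_0) tensored with

$$D(E(C_1[1]))\to \mathbf S(E(C_1[1]))\to \mathbf G(C_1[1]).$$

This is a quasi-isomorphism by Lemma 2.2(a) and Theorem 4(a). Hence φ_P = θψ is a quasi-isomorphism.

For naturality, let f(x) = Σ a_i x_i. Lemma 3.1(a) gives

$$\tau_q(fx)=\sum_i a_i^{\,q}\,\tau_q(x_i)+\sum_{i<l}(a_ia_l)^{q/2}\,\eta_{q/2}(x_i)\,\eta_{q/2}(x_l), \tag{6}$$

where the second sum is present only for p = 2. In that case Lemma 3.1(b) says exactly that ψ(ξ(y_{1,q}(x_i))) represents η_{q/2}(x_i) modulo 2. So (6) is the image under ψ of formula (1), as required.

### Type m ≥ 3

Put C = P[−2], a block of type m−2. Since C is minimal, its basis is a basis of H_*(C/p). Hence

$$E(C)=C\oplus\bigoplus_q\,(M_{m-2,q}\oplus M_{m-1,q}),$$

where M_{j,q} has one copy of T_j for each basis element x of C_j. It is a block of type j < m. Identify the generators of this copy with y_{j,q}(x) and z_{j,q}(x).

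The definition of the generators gives an identification of dgas

$$X(P)=\Big(X(C)\otimes\bigotimes_{j,q}X(M_{j,q})\Big)\langle2\rangle, \tag{7}$$

where the weights in X(M_{j,q}) are multiplied by q. To check this, let x be a basis element of P of degree λ. Its immediate descendants with j ≤ λ−4 are those of x in X(C). Those with j = λ−2 lie in the basis of M_{j,q}. Degrees agree, because raising e by 2w raises j + q(e−j) by 2qw.

By induction we have φ_C and every φ_{M_{j,q}}. Their product maps the bracket in (7) quasi-isomorphically to **S**(E(C)). Follow it by Nu: **S**(E(C)) → **G**(C) and then by θ. This defines the quasi-isomorphism φ_P.

We check naturality in **G**(C′)⊗R, on each factor of (7).

*The factor X(C).* Here X(f) restricts to X(f[−2]), and **S**(C) → **G**(C) is strictly natural. So the induction hypothesis applies.

*A factor X(M), with M = M_{j,q} and (p,j) ≠ (2,1).* Let f_M: M⊗R → M′⊗R be given by the q-th powers of the matrix entries of f on C_j. By (1), X(f) restricts to X(f_M). By Lemmas 3.1(a) and 2.1(b), **G**(f)s ≃ s f_M on M. Lemma 2.1(a) and the induction hypothesis now give

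$$\mathbf G(f)\circ Nu\circ\phi_M\ \simeq\ Nu\circ \mathbf S(f_M)\circ\phi_M\ \simeq\ Nu\circ\phi_{M'}\circ X(f_M).$$

*A factor X(M_{1,q}), with p = 2.* This block has type 1, so its only y-generators are the y_{1,q}(x). For these, (6) and Lemma 3.1(b) give the assertion exactly as in type 2.

This completes the induction. The block case is all that Theorem 2 needs.

### Arbitrary minimal complexes

Basis elements of degree at most 2 have no descendants. For a basis element v of degree m ≥ 3, put T = T_{m−1}, and let c_v: T → P send the top generator to v. Identify the descendants of v with those of the top generator of T.

Define φ′_P to be the identity on P, and to be **S**(c_v)φ_T on the descendants of v. We show that the maps φ′_P satisfy the theorem.

*Naturality.* Suppose f(v) = Σ a_i v_i. Then f c_v = c′a, where a = (a_i): T → ⊕_i T and c′ = (c_{v_i}): ⊕_i T → P′.

Consider the sub-dga of X(⊕_i T) generated, with divided powers, by ⊕_i T and the descendants of its top generators. Let ρ map it to X(P′), by c′ and the identification of descendants. By naturality for the inclusions T → ⊕_i T and Lemma 2.1(c), we have **S**(c′)φ_{⊕T} ≃ φ′_{P′}ρ on this sub-dga.

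For a y-descendant of v, formula (1) gives ρX(a)y = X(f)y. Naturality for the block map a therefore gives, in mod p homology,

$$\mathbf S(f)\phi'_P(y)=\mathbf S(c')\mathbf S(a)\phi_T(y)=\mathbf S(c')\phi_{\oplus T}X(a)y=\phi'_{P'}X(f)y.$$

*Quasi-isomorphism.* If f is an isomorphism over k, so is X(f). Indeed, on generators it is an invertible linear map plus terms in generators of smaller weight. So we may change the basis of P. By Künneth we then reduce to P = k[m], or to P = (p^e: k → k) with e ≥ 1.

By the block case, X(P)/p and H_*(**S**(P)/p) have the same finite dimension in each weight. By Nakayama's lemma it suffices to show that φ′_P is surjective on mod p homology.

Let P = k[m]. We may assume m ≥ 3. The map c_v has a section modulo p, so **S**(c_v)φ_T is surjective on mod p homology. It is null-homotopic on the span of the descendants of the bottom generator, by naturality for k[m−1] → T. By Lemma 2.1 it factors through φ′_P up to homotopy. This proves surjectivity.

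Let P have rank two, with bottom generator v_0 and top generator v_1. On X(kv_0), the maps φ_P and φ′_P have the same image in mod p homology, namely the image of H_*(**S**(kv_0)/p). On the sub-dga generated, with divided powers, by P and the descendants of v_1, they are homotopic, by naturality for the block map c_{v_1}. These two subalgebras generate X(P). So φ′_P has the same image as φ_P and is surjective. ∎

## 6. Eilenberg–Mac Lane spaces

**Proof of Theorem 2.** We need the naturality of the Dold–Puppe equivalence, due to Zakharov [Z1]. We recall the argument, since we use it at chain level.

Let V be a pointed Kan complex that is a Moore space of type (A,n). Its reduced free simplicial abelian group Ṽ is a model of K(A,n). The ring map

$$\operatorname{Sym}(\tilde V)\cong\mathbb Z[SP^\infty V]\to\mathbb Z[\tilde V],\qquad v\mapsto[v]-[0],$$

is natural in V. It is a weak equivalence by the Dold–Thom theorem.

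Since n ≥ 2, every homomorphism A → A′ is induced by some map V → V′. Under homotopy equivalences Ṽ⊗k ≃ KP and Ṽ′⊗k ≃ KP′ inducing the identity on π_n, this map becomes homotopic to Kf. Hence **S**(P) ≃ C_*(K(A,n);k), multiplicatively and naturally up to homotopy. Now apply Theorem 1. ∎

**Proof of Theorem 3.** Let B(A) be the normalized bar complex of A, that is, N of the simplicial group ring of its nerve. For νg = 0, put

$$\kappa(g,\nu)=\sum_{t=1}^{\nu-1}[tg\,|\,g].$$

The classical quasi-isomorphism Y(A) → B(A) [C, Exp. 11] is the dga map with x_i ↦ [g_i] and y_i ↦ κ(g_i,ν_i). By Lemma 2.1(a), it suffices to construct a homotopy on the span of each pair x_i, y_i. We drop the index i.

Let Z = B_2(A′)/dB_3(A′). The rule

$$(b,g)(b',g')=(b+b'+[g|g'],\ g+g')$$

makes Z×A′ a central extension of A′ by Z. The map δ(b,g) = db + [g] is a homomorphism from this group to B_1(A′).

Put σ(g) = (0,g). If νg = 0, then σ(g)^ν = κ(g,ν). The commutator of σ(g) and σ(g′) is the shuffle product [g][g′] = [g|g′] − [g′|g]. Write

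$$\prod_j\sigma(g'_j)^{a_j}=(h,f(g)).$$

Applying δ gives dh = Σ_j a_j[g′_j] − [f(g)]. If ν > 0, raising to the ν-th power gives, in Z,

$$\sum_{\nu'_j>0}\frac{\nu a_j}{\nu'_j}\,\kappa(g'_j,\nu'_j)-\binom\nu2\sum_{j<l}a_ja_l\,[g'_j][g'_l]=\nu h+\kappa(f(g),\nu).$$

Lift h to B_2(A′). The two sides then differ by a boundary db, and x ↦ h, y ↦ b is the required homotopy. This proves (2).

After inverting 2, the quadratic term in (2) is ν times a cycle, so a further homotopy removes it. What remains is D applied to a lift of f to the resolutions. Lemma 2.2(a) then gives a natural isomorphism H_*(A;ℤ[½]) ≅ L_*Sym(A,1)⊗ℤ[½]. Décalage gives the stated form, and filtered colimits extend it to all A. ∎

## 7. Consequences

**Free groups at odd primes.** Let Q_n be the complex spanned by the generators of X(k[n]). For R = k we have a^w ≡ a mod p. By Lemma 2.1(c), applied after composing with the homotopy equivalence φ_{P′}, the exponents in (1) may be dropped. So for p odd, n ≥ 2 and A free,

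$$H_*(K(A,n);\mathbb Z_{(p)})\cong H_*\big(D(A\otimes Q_n)\big)$$

as functors to graded rings.

**Cup products.** We have X(P⊕P) = X(P)⊗X(P). Since the equivalence of Theorem 2 is multiplicative and natural for the two inclusions, this identification corresponds to the Künneth map. The cup product of K(A,n) is therefore dual to X(Δ), where Δ: P → P⊕P is the diagonal. By (1),

$$X(\Delta)\,y=y\otimes1+1\otimes y+\xi(y)\otimes\xi(y).$$

For odd p all generators are primitive. So H^*(K(A,n);ℤ_(p)) is, naturally in A, the cohomology ring of the free graded commutative dga on the duals of the generators. A small dga model for the cohomology ring of a single space is the subject of [Z2]; the point here is naturality.

**The filtration in Theorem 5 is needed.** Take p = 2 and A free, and consider L_3Γ⁴(A,1) = L_{11}Sym⁴(A,3). In this case (3) is

$$(\Lambda^2A\otimes A/2)\ \oplus\ L_1\Lambda^2(A/2).$$

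The first summand vanishes on ℤ and the second is quadratic. So for this functor, the diagonal ℤ → ℤ³ followed by projection to the third cross-effect is zero.

In X(k[3]), let x be the basis element, and put z = z_{1,2}(x) and y = y_{1,2}(x). Then zy is a cycle of degree 11 and weight 4. By (1), the diagonal sends it to

$$(z_1+z_2+z_3)\,(y_1+y_2+y_3+x_1x_2+x_1x_3+x_2x_3).$$

Its component in the third cross-effect is z_1x_2x_3 + z_2x_1x_3 + z_3x_1x_2. This is nonzero modulo 2, so it is not a boundary. Hence L_3Γ⁴(−,1) is not isomorphic to (3), which completes the proof of Theorem 5. Its 2-primary part is the functor called Φ⁴ in [BMT].

The same calculation with the cycle xy in Y(ℤ/2), using (2), recovers Mikhailov's non-splitting of Λ³A → H_3(A).
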